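\documentclass[12pt,a4paper]{amsart}
\usepackage{a4wide,amsmath,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Ch}{\widehat{\mathbb{C}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cl}[1]{\overline{#1}}
\renewcommand{\qedsymbol}{$\blacksquare$}
\newcommand{\qedd}{\hfill$\square$}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem*{question}{Question}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\title[A Landing Theorem in the Eremenko--Lyubich Class]{A Landing Theorem for
Periodic Rays\\ of Entire Functions with Bounded Singular Set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every periodic ray of a transcendental entire function with a
bounded set of singular values lands at a repelling or parabolic periodic point.
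The singular set may be infinite, and nothing is assumed about its orbit or about
the order of the function. For an arbitrary entire function, we show that a
periodic ray lands provided that each backward orbit on it is bounded. We also
construct an entire function with a fixed ray that does not land, even on the
Riemann sphere.
\end{abstract}
\maketitle

\section{Introduction}

Much of the combinatorial theory of polynomials rests on a theorem of Douady and
Hubbard: if no critical value escapes, then all periodic external rays land, at
repelling or parabolic points \cite[Theorem 18.10]{M}. Puzzles, wakes and
separation theorems are all built from such rays.

The natural transcendental setting for this theory is the \emph{Eremenko--Lyubich
class} $\B$. It consists of the transcendental entire functions whose singular set
$S(f)$, the closure of the set of critical and finite asymptotic values, is
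bounded. The escaping points of a function of finite order in $\B$ are organized in
dynamic rays \cite{RRRS}, and one would like to know that the periodic ones land
when no singular value escapes. This question was raised for functions of finite
order in \cite{MB}, and for the class $\B$ in \cite[Appendix]{BR}. The purpose of
this article is to answer it.

By a \emph{periodic ray} of an entire function $f$ we mean an injective curve
$\gamma:\R\to\C$ such that, for some $n\geq1$,
\[ f^n(\gamma(t))=\gamma(t+1)\quad\text{for all }t,\qquad\text{and}\qquad
   \lim_{t\to+\infty}\gamma(t)=\infty. \]
The ray \emph{lands} if $\gamma(t)$ has a limit in $\C$ as $t\to-\infty$. Up to
parametrization, this includes the unbroken periodic dynamic rays of \cite{R1} and
\cite{RRRS}. No smoothness is required.

\begin{thm}\label{thm:main}
Let $f\in\B$. Then every periodic ray of $f$ lands at a repelling or parabolic
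periodic point.
\end{thm}

\begin{remark}
Dynamic rays are first constructed near $\infty$, that is, for large $t$, and then
extended by pulling back. The extension can fail only if the orbit of the ray runs
into a singular value. So if no singular value of $f$ escapes, every periodic ray
defined near $\infty$ extends to all of $\R$, and lands by Theorem~\ref{thm:main}.
\end{remark}

Most earlier results use hyperbolic contraction in the complement of the
postsingular set, and hence need to control that set. Landing was proved in this
way for certain exponential maps by Schleicher and Zimmer \cite{SZ}, for
geometrically finite functions by Mihaljevi\'c-Brandt \cite{MB}, and for functions
with bounded postsingular set by Deniz \cite{D} and by Benini and Rempe \cite{BR};
see also \cite{R2}. These arguments give nothing when the postsingular set is the
whole plane. Rempe \cite{R1} overcame this difficulty for the maps $e^z+\kappa$ by
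means of holomorphic motions and the landing of parameter rays. As he points out,
that proof depends on the parameter space being one-dimensional. A function in
$\B$, on the other hand, may have an infinite-dimensional parameter space, a
singular set with interior, and wandering domains \cite{Bi}.

Our proof takes place in the dynamical plane, and the postsingular set does not
appear in it. We join a point of the ray to $\infty$ by a curve, and pull this
curve back along the ray. If consecutive pullbacks keep crossing, they enclose
domains on which all the relevant inverse branches exist. If they stop crossing,
they fence off one side of the ray for good. In the second case infinitely many
singular values could still interfere. We then vary the curve, and use a
length--area estimate to show that its pullbacks would have to recede to $\infty$.
This turns out to be incompatible with either behavior on the other side of the
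ray.

The ingredients are classical. That intersections of curves do not increase under
pullback is familiar from Thurston's theory, the fencing argument is in the spirit
of Brouwer's translation arcs, and the length--area estimate is modeled on the
proof of the Gross star theorem \cite{N}.

We also determine how much survives without any hypothesis on $S(f)$.

\begin{thm}\label{thm:bounded}
Let $\gamma$ be a periodic ray of an arbitrary transcendental entire function.
Suppose that, for each $t$, the sequence $(\gamma(t-j))_{j\geq0}$ is bounded. Then
$\gamma$ lands at a repelling or parabolic periodic point.
\end{thm}

\begin{thm}\label{thm:example}
There is a transcendental entire function with a fixed ray $\gamma$ and a number
$t_0$ such that $\gamma(t_0-j)\to\infty$, while $\gamma(t-j)$ converges to a
repelling fixed point for every $t\notin t_0+\Z$. In particular, $\gamma(t)$ has no
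limit in $\Ch$ as $t\to-\infty$.
\end{thm}

Thus the hypothesis $f\in\B$ cannot be dropped from Theorem~\ref{thm:main}, and
Theorem~\ref{thm:bounded} does not allow even one exceptional orbit.

Several results of Benini and Fagella \cite{BF1,BF2} were proved under the
assumption that periodic rays land. Theorem~\ref{thm:main} removes this assumption.
For example, we obtain the following.

\begin{cor}
Let $f\in\B$ have finite order, and suppose that no singular value escapes. Then
any two periodic Fatou components are separated by a pair of periodic rays with a
common landing point. If $f$ has $q<\infty$ singular orbits, then at most $q$
repelling cycles fail to be landing points of periodic rays.
\end{cor}

Functions of infinite order need not have rays at all. We do not treat the more
general sets that replace them in \cite{BR}.

\subsection*{Organization of the article}
Section~\ref{sec:rays} collects what we need about the class $\B$, and reduces
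landing to the existence of inverse branches. Sections~\ref{sec:accesses} and
\ref{sec:free} study one side of a ray at a time. Theorem~\ref{thm:main} is proved
in Section~\ref{sec:landing}, and the other two theorems in
Sections~\ref{sec:bounded} and \ref{sec:example}.

\subsection*{Notation and preliminaries}
We write $\Ch$ for the Riemann sphere and $D(z,r)$ for an open disk. Closures and
boundaries are taken in $\C$. The class $\B$ is closed under iteration, so it
suffices to consider \emph{fixed} rays. From now on, $f$ is a transcendental entire
function and $\gamma$ is a ray with $f(\gamma(t))=\gamma(t+1)$.

We orient $\gamma$ by increasing $t$. By the Schoenflies theorem, each subarc has a
left and a right side, and $f$ preserves these near every point of $\gamma$ that is
not critical. We call $t$ \emph{ordinary} if $\gamma(t+\Z)$ contains no critical
point; only countably many $t$ are not. We often use the fact that an entire
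function which is injective on a Jordan curve is injective on the closed domain
bounded by it.

Proofs end with $\blacksquare$, and statements quoted from the literature end with
$\square$.

\section{Periodic Rays and Inverse Branches}\label{sec:rays}

\subsection*{Regular points}
Let $I$ be an open interval, and let $H\supset\gamma(I)$. By a \emph{system of
branches} on $H$ we mean a sequence of continuous maps $L_n:H\to\C$ with
\[ f^n\circ L_n=\operatorname{id}\qquad\text{and}\qquad
   L_n(\gamma(s))=\gamma(s-n)\quad(s\in I). \]
These maps are injective, and holomorphic in the interior of $H$. We say that $t$
is \emph{regular} if, for some integer $j$ and some $I\ni t-j$, there is a system
of branches on a neighborhood of $\gamma(I)$. We say that $t$ is
\emph{right-regular} if there is one on the union of $\gamma(I)$ and a Jordan
domain adjacent to $\gamma(I)$ on the right. \emph{Left-regular} is defined in the
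same way.

If an integer $j$ has one of these properties, so does every larger one. A number
that is both left- and right-regular is regular, because the two systems agree on
the arc.

The ray contains no periodic points, so we can always shrink $H$ until it avoids a
given cycle of period two. Then all $L_n$ omit this cycle, and hence form a normal
family.

\begin{prop}\label{prop:regular}
If every $t\in\R$ is regular, then $\gamma(t)$ has a limit in $\Ch$ as
$t\to-\infty$. If this limit is finite, it is a repelling or parabolic fixed point.
\end{prop}
\begin{proof}
Consider a system of branches on a disk $N$ around $\gamma(t)$, and suppose that a
subsequence $L_{n_k}$ has a nonconstant limit $L$. Then some disk $B$ around
$L(\gamma(t))$ satisfies $f^{n_k}(B)\subset N$ for all large $k$. This is
impossible, since $B$ contains points of $\gamma$, and these escape. So all limit
functions are constant.

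By compactness of $\R/\Z$, the spherical diameter of $\gamma([-j-1,-j])$ tends to
zero. Hence every finite limit point of $\gamma(t)$, as $t\to-\infty$, is fixed by
$f$. The set of limit points in $\Ch$ is connected and countable, so it is a single
point. It cannot be an attracting fixed point, and the Snail Lemma
\cite[Lemma 16.2]{M} gives the last claim.
\end{proof}

\subsection*{The class $\B$}
The following facts are standard; see \cite[Section 2]{EL} and
\cite[Section 2]{BR}.

\begin{prop}\label{prop:classB}
Let $f\in\B$, let $R$ be sufficiently large, and set $U:=\{|z|>R\}$.
\begin{enumerate}
\item The map $f:f^{-1}(U)\to U$ is a covering, and $|zf'(z)/f(z)|\geq2$ on
$f^{-1}(U)$. For $R'>R$, each component of $\{|f|=R'\}$ is an analytic curve
tending to $\infty$ in both directions.
\item Let $W$ be obtained from $U$ by removing a simple curve from $\partial U$ to
$\infty$. Each component $F$ of $f^{-1}(W)$ is mapped conformally onto $W$, and
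$f(z)\to\infty$ as $z\to\infty$ in $F$. A compact set meets only finitely many of
these components.\qedd
\end{enumerate}
\end{prop}

When $f\in\B$, we fix such an $R$, with $S(f)\cup\{\gamma(0)\}\subset D(0,R)$. We
form $W$ by removing the part of $\gamma$ that follows its last exit from
$\cl{D(0,R)}$. The components of $f^{-1}(W)$ are called \emph{fundamental domains}.

\begin{prop}\label{prop:far}
Let $f\in\B$, and suppose that $\gamma(t-j)\to\infty$ as $j\to\infty$.
\begin{enumerate}
\item\label{far:a} The number $t$ is regular, and $\gamma(I-j)\to\infty$ uniformly
for some open interval $I\ni t$.
\item\label{far:b} There is no sequence of paths $\alpha_j$ in $U$, defined for all
large $j$, such that $\alpha_j$ joins $\gamma(t-j)$ to $\gamma(t-j-1)$ and
$f\circ\alpha_{j+1}=\alpha_j$.
\end{enumerate}
\end{prop}
\begin{proof}
By Proposition~\ref{prop:classB}, lifting a path in $U$ at least halves its length
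in the metric $|dz|/|z|$. Choose $j_0$ such that $|\gamma(t-j)|>eR$ for
$j\geq j_0$. The disk of radius $1$ around $\gamma(t-j_0)$ in this metric pulls
back univalently into the disk of radius $2^{j_0-j}$ around $\gamma(t-j)$. By
uniqueness of lifts, these branches follow $\gamma$. This proves (\ref{far:a}).

In (\ref{far:b}), we may replace the first path by a rectifiable one that is
homotopic to it in $U$. Lifting the homotopy, and repeating, shows that the infimum
of the lengths in the homotopy class of $\alpha_j$ decreases geometrically. (In
logarithmic coordinates $U$ is a half-plane, so this infimum is the same in $U$ as
in $\C\setminus\{0\}$.) Hence $\gamma(t-j)$ has a finite limit, which is a
contradiction.
\end{proof}

\section{Accesses to a Periodic Ray}\label{sec:accesses}

In this section and the next, $f\in\B$. Everything is stated for the right side of
$\gamma$, and holds equally for the left.

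Let $t$ be ordinary. A (right) \emph{access} at $t$ is a simple curve
$\beta:[0,b)\to\C$ that starts at $\gamma(t)$, leaves $\gamma$ to the right, tends
to $\infty$, and does not meet $\gamma([t-2,\infty))$ again.

Lift $\beta$ under $f$ as far as possible, starting at $\gamma(t-1)$ and making an
arbitrary choice at any critical point. We obtain a simple curve
$\beta_1:[0,b_1)\to\C$ with $b_1\leq b$ and $f\circ\beta_1=\beta$. It tends to
$\infty$; if $b_1<b$, then $\beta(b_1)$ is an asymptotic value. So $\beta_1$ is an
access at $t-1$. Continuing, we obtain accesses $\beta_j:[0,b_j)\to\C$ at $t-j$,
which we call the \emph{lifts} of $\beta=\beta_0$.

An access is \emph{free} if its lifts are pairwise disjoint and each of them meets
the whole ray $\gamma$ only in its initial point.

\begin{prop}\label{prop:fence}
If $\beta_0\cap\beta_1=\emptyset$, then $\beta$ is free.
\end{prop}
\begin{proof}
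Applying $f^j$, we see that $\beta_j\cap\beta_{j+1}=\emptyset$ for all $j$. The set
$\beta_j\cup\gamma([t-j,\infty))\cup\{\infty\}$ is a Jordan curve in $\Ch$. Let
$V_j$ be the complementary domain that lies to the right of
$\gamma([t-j,\infty))$. Since $\beta_j$ leaves to the right,
$\gamma(s)\notin\cl{V_j}$ when $s$ is slightly smaller than $t-j$. Moreover,
$\beta_j$ is a crosscut of $V_{j+1}$ from $\gamma(t-j)$ to $\infty$. Therefore
$V_j\subset V_{j+1}$, and the lifts are pairwise disjoint.

Suppose that $\gamma(s)\in\beta_j$ for some $s\neq t-j$. We call $t-j-s$ the
\emph{lag} of this intersection. By the definition of an access, every lag is
greater than $2$. Now $\gamma(s)\in V_{j+1}$, so $\gamma$ meets $\partial V_{j+1}$
at some time $s'\in(s,t-j-1)$. As $\gamma$ is injective,
$\gamma(s')\in\beta_{j+1}$. The lag of this new intersection is
\[ t-j-1-s'<(t-j-s)-1. \]
Repeating the argument, we reach a lag smaller than $2$, which is impossible.
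\end{proof}

For a free access, the proof shows that the domains $V_j$ do not meet $\gamma$. We
call
\[ \Sigma_j:=V_{j+1}\setminus\cl{V_j} \]
its \emph{sectors}. They are pairwise disjoint Jordan domains in $\Ch$. The sector
$\Sigma_j$ is bounded by $\beta_j$, $\gamma([t-j-1,t-j])$ and $\beta_{j+1}$, so
\begin{equation}\label{eq:boundary}
 f(\partial\Sigma_{j+1})\subset\partial\Sigma_j .
\end{equation}

\begin{prop}\label{prop:crossing}
Either there is a free right access, or every real number is right-regular.
\end{prop}
\begin{proof}
Let $t$ be ordinary. We first find an access $\beta$ at $t$ for which
$\beta_0\cap\beta_1$ is finite. Take a component of $\{|f|=R'\}$, where $R'>R$.
Since $f\to\infty$ along $\gamma$, a tail of this curve is disjoint from
$\gamma([t-2,\infty))$. We obtain $\beta$ by joining $\gamma(t)$ to this tail by a
polygonal arc whose vertices accumulate at most at $\gamma(t)$. We choose the edges
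in general position, so that $f$ maps no subarc of $\beta$ into $\beta$.

Along $\beta_1$, the function $f$ tends to $\infty$ or to an asymptotic value, so
$|f|\neq R'$ on a tail of $\beta_1$. Thus $\beta_0\cap\beta_1$ is compact. It
contains neither initial point. If it were infinite, then by analyticity $f$ would
map a subarc of $\beta$ into $\beta$. So it is finite.

Now consider the finite sets
\[ E_j:=\{(u,u'):\ u<b_j,\ u'<b_{j+1},\ \beta_j(u)=\beta_{j+1}(u')\}. \]
Applying $f$ shows that $E_{j+1}\subset E_j$. So $E_j=E$ is constant for
$j\geq j_0$, say. If $E$ is empty, then $\beta_{j_0}$ is free by
Proposition~\ref{prop:fence}.

Otherwise, choose $(u,u')\in E$ with $u'$ minimal. For $j\geq j_0$,
\[ \lambda_j:=\beta_j([0,u])\cup\gamma([t-j-1,t-j])\cup\beta_{j+1}([0,u']) \]
is a Jordan curve in $\C$, and $f$ maps $\lambda_{j+1}$ homeomorphically onto
$\lambda_j$. Hence $f$ is a homeomorphism between the closed domains bounded by
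these curves, and the inverses define a system of branches inside
$\lambda_{j_0}$. The arc $\gamma((t-j_0,\infty))$ is unbounded and disjoint from
$\lambda_{j_0}$, so it lies outside. Looking near $\gamma(t-j_0)$, we see that the
inside of $\lambda_{j_0}$ is to the right of $\gamma$. Thus every $s\notin t+\Z$ is
right-regular.

If there is no free access, we apply this to two ordinary numbers that are distinct
modulo $1$.
\end{proof}

\section{Free Accesses}\label{sec:free}

Since $S(f)$ may be infinite, it can meet every sector of a free access. We
distinguish two cases, according to how the lifts approach $\infty$. A free access
is \emph{stationary} if some fundamental domain contains tails of infinitely many
of its lifts. It \emph{recedes} if its lifts tend to $\infty$ uniformly, that is,
if each compact set meets only finitely many of them.

\begin{prop}\label{prop:stationary}
If there is a stationary free access at $t$, then every $s\notin t+\Z$ is
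right-regular.
\end{prop}
\begin{proof}
Let $F$ be the fundamental domain in question. We say that a set is \emph{almost
contained} in $F$ if its part outside $F$ is bounded.

Suppose that $\beta_j$ and $\beta_k$, where $j<k$, have tails in $F$. Join these
tails to obtain a simple curve in $F$ that tends to $\infty$ in both directions.
Its image is a curve of the same kind in $W$. As $\C\setminus W$ is connected, one
side of the image lies in $W$, and so one side of the curve itself lies in $F$.
Outside a bounded set, the curve agrees with the boundary of
$V_k\setminus\cl{V_j}$. Hence either $V_k\setminus\cl{V_j}$ or its complement is
almost contained in $F$.

The first of these sets contains $\cl{\Sigma_i}\setminus\gamma$ for $j<i<k-1$, and
the second contains $\cl{\Sigma_i}$ for $i\geq k$. Since $k$ can be taken
arbitrarily large, $\cl{\Sigma_i}$ is almost contained in $F$ for all large $i$.

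For such $i$, we have $f(z)\to\infty$ as $z\to\infty$ in $\cl{\Sigma_{i+1}}$.
Therefore $f$ maps $\partial\Sigma_{i+1}$ homeomorphically onto $\partial\Sigma_i$.
Cut $\Sigma_{i+1}$ by a crosscut from $\beta_{i+1}$ to $\beta_{i+2}$ close to
$\infty$. Since $f$ is injective on $F$, it is injective on the boundary of the
bounded piece, and hence on that piece. So $f$ is injective and proper on
$\cl{\Sigma_{i+1}}$. As it preserves the sides of $\gamma$, it maps
$\cl{\Sigma_{i+1}}$ homeomorphically onto $\cl{\Sigma_i}$. The inverses give the
required system of branches.
\end{proof}

The next result is the main step in handling an infinite singular set.

\begin{prop}\label{prop:dichotomy}
At least one of the following holds.
\begin{enumerate}
\item\label{alt:regular} Every real number is right-regular.
\item\label{alt:recede} The numbers at which there is a receding free right access
are dense modulo $1$.
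\end{enumerate}
\end{prop}
\begin{proof}
Suppose that (\ref{alt:regular}) fails. By Proposition~\ref{prop:crossing}, there
is a free access at some $t$; let $\Sigma_j$ be its sectors. Let $\varphi$ map the
upper half-plane conformally onto $\Sigma_0$, with $\varphi(\infty)=\infty$. It
extends homeomorphically to the boundary, and takes some bounded interval $J$ onto
$\gamma((t-1,t))$.

For all but countably many $x\in J$, the curve $\beta^x(y):=\varphi(x+iy)$ starts
at an ordinary point and contains no critical value of any iterate of $f$. We
consider only such $x$. Then $\beta^x$ is an access. By \eqref{eq:boundary} and
induction, its lift $\beta^x_j:[0,b_j(x))\to\C$ lies in $\Sigma_j$, apart from the
initial point. So $\beta^x$ is free. By Proposition~\ref{prop:stationary}, at most
one of these accesses is stationary. We show that almost all of them recede.

Let $\Phi_j$ be the branch of $f^{-j}\circ\varphi$ obtained by continuation along
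vertical lines from the ordinary points of $J$. It is holomorphic and injective on
an open set, it takes values in $\Sigma_j$, and $\Phi_j(x+iy)=\beta_j^x(y)$. Let
$\ell_j(x,Y)$ be the spherical length of the part of $\beta^x_j$ with $y\leq Y$.
The sectors are disjoint, so the Cauchy--Schwarz inequality gives
\[ \sum_j\int_J\ell_j(x,Y)^2\,dx\leq Y\sum_j\operatorname{area}(\Sigma_j)\leq4\pi Y,\]
where the area is spherical. Hence, for almost every $x$,
\begin{equation}\label{eq:short}
 \ell_j(x,Y)\to0\quad(j\to\infty)\qquad\text{for every }Y>0 .
\end{equation}

Fix such an $x$, for which $\beta^x$ is not stationary. Let $A=\cl{D(0,r)}$, where
$r>R$. Let $y_j$ be the last time at which $\beta^x_j$ belongs to $A$, or $0$ if
there is none. We claim that
\begin{equation}\label{eq:monotone}
 y_{j+1}\leq y_j\qquad\text{for all large }j .
\end{equation}
This is clear if $b_{j+1}(x)\leq y_j$. Otherwise, note that $\beta^x_j(y)\in W$ for
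$y>y_j$, because $\beta^x_j$ avoids $\gamma$. So the part of $\beta^x_{j+1}$ with
$y>y_j$ lies in a single fundamental domain. Only finitely many fundamental domains
meet $A$, and each contains tails of only finitely many lifts. For large $j$, this
part is therefore disjoint from $A$, which proves \eqref{eq:monotone}.

Choose $Y>\sup_jy_j$. The part of $\beta^x_j$ with $y\geq Y$ lies outside $A$. The
part with $y\leq Y$ contains points outside $A$, and its spherical length tends to
zero by \eqref{eq:short}. So $\beta^x_j$ avoids $D(0,r/2)$ for large $j$. As $r$
was arbitrary, $\beta^x$ recedes.
\end{proof}

\section{Landing of Periodic Rays}\label{sec:landing}

It remains to compare the two sides of the ray.

\begin{prop}\label{prop:nofar}
If $f\in\B$, then there is no $t$ with $\gamma(t-j)\to\infty$ as $j\to\infty$ and
at which there is a receding free access.
\end{prop}
\begin{proof}
Suppose that $\beta$ is such an access, say on the right. Let $I$ be the interval
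from Proposition~\ref{prop:far}(\ref{far:a}). We apply
Proposition~\ref{prop:dichotomy} to the left side.

Suppose first that every number is left-regular. After decreasing $t$ by an
integer, finitely many of the corresponding systems of branches cover the arc
$\gamma([t-1,t])$. They agree along the arc, so they combine to a system on a thin
one-sided neighborhood of it. By Proposition~\ref{prop:far}(\ref{far:a}), the
branches also extend to small disks around the two endpoints. We obtain a domain
$H$, containing a path $\alpha$ from $\gamma(t)$ to $\gamma(t-1)$, on which the
$L_n$ form a normal family. Each limit function takes the value $\infty$ at
$\gamma(t)$, and so is identically $\infty$. Hence the paths $L_n\circ\alpha$ lie
in $U$ for large $n$, contradicting Proposition~\ref{prop:far}(\ref{far:b}).

In the other case, there is $t'\in I\setminus\{t\}$ such that, for large $j$, the
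lifts $\beta'_j$ of some receding free left access start at $\gamma(t'-j)$. The
union of $\beta_j$, $\beta_j'$ and the arc of $\gamma$ between their initial points
tends to $\infty$ uniformly. Fix $j$ so large that it lies in $U$, and that $t-j$
and $t'-j$ are negative.

Following the two accesses until they meet, possibly at $\infty$, we obtain a
Jordan curve $c\subset U\cup\{\infty\}$ that meets $\gamma$ exactly in this arc. One
access leaves to the right and the other to the left. So the two remaining parts of
$\gamma$ lie on opposite sides of $c$. One of them contains $\gamma(0)$, and thus
lies on the same side as $\cl{D(0,R)}$. Consequently $\gamma(s)\in U$ for all
sufficiently negative $s$. The arcs of $\gamma$ itself now contradict
Proposition~\ref{prop:far}(\ref{far:b}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The initial points of the lifts of a receding access tend to $\infty$. So, by
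Proposition~\ref{prop:nofar}, there are no receding free accesses on either side.
By Proposition~\ref{prop:dichotomy}, every $t$ is left- and right-regular, and
hence regular. By Proposition~\ref{prop:regular}, $\gamma(t)$ has a limit in $\Ch$
as $t\to-\infty$. This limit is finite by
Proposition~\ref{prop:far}(\ref{far:b}), so it is a repelling or parabolic fixed
point.
\end{proof}

\section{Proof of Theorem~\ref{thm:bounded}}\label{sec:bounded}

Here the place of Proposition~\ref{prop:classB} is taken by the observation that
only finitely many critical points matter in a bounded region. The same
observation is used, in a different way, in \cite{PRW}.

\begin{proof}[Proof of Theorem~\ref{thm:bounded}]
By Proposition~\ref{prop:regular}, it suffices to show that every $t$ is regular.
The points $z_n:=\gamma(t-n)$, $n\geq0$, are distinct and lie in some disk
$D(0,r-1)$. After decreasing $t$ by an integer, none of them is critical. Since
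$z_0$ escapes, we can choose $k\geq1$ and $\rho_0\in(0,1)$ such that $|f^k|>r$ on
$D(z_0,\rho_0)$.

Let $L_n$ be the branch of $f^{-n}$ that takes $z_0$ to $z_n$. Let
$\rho_n\in(0,\rho_{n-1}]$ be maximal such that $L_n$ is defined on $D(z_0,\rho_n)$
with values in $D(0,r)$. Write $G_n:=L_n(D(z_0,\rho_n))$, and let $a_n$ be the area
of $G_n$. We must show that $\inf\rho_n>0$.

If $m>n+k$, then $f^{n+k}$ maps $G_m$ into $D(0,r)$ and $G_n$ into its complement.
So no point belongs to more than $k+1$ of these sets. It follows that
$\sum a_n<\infty$. It also follows that, for large $n$, the set $G_n$ contains none
of the finitely many critical values of $f|_{\cl{D(0,r)}}$.

Suppose that $s_n:=\rho_{n+1}/\rho_n<1$ for such an $n$. Then $\cl{G_{n+1}}$ meets
$\partial D(0,r)$, since otherwise $L_{n+1}$ could be continued to a larger disk.
Thus $G_{n+1}$ has diameter at least $1$. As $f$ is nonconstant, the set
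$f(G_{n+1})=L_n(D(z_0,\rho_{n+1}))$ has diameter at least $2c$, where $c>0$ depends
only on $f$ and $r$. The Cauchy--Schwarz inequality, applied to the Taylor series
of $L_n$, gives
\[ c^2\leq\frac{a_n}{\pi}\log\frac1{1-s_n^2},\qquad\text{and hence}\qquad
   1-s_n^2\leq e^{-\pi c^2/a_n}\leq\frac{a_n}{\pi c^2}. \]
Therefore $\prod s_n>0$, as required.
\end{proof}

\section{A Fixed Ray That Does Not Land}\label{sec:example}

The ray in Theorem~\ref{thm:example} has the shape of a comb, with ever longer
horizontal teeth. We use Arakelyan's approximation theorem in the following form
\cite{A}, \cite[Chapter IV]{G}.

\begin{prop}\label{prop:arakelyan}
Let $E\subset\C$ be closed, and suppose that $\Ch\setminus E$ is connected and
locally connected at $\infty$. Let $\phi$ be continuous on $E$ and holomorphic in
its interior, and let $\varepsilon>0$. Then there is an entire function $u$ with
$|u(z)-\phi(z)|<\varepsilon(1+|z|)^{-3}$ on $E$.\qedd
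\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:example}]
\emph{The function.} We set $f_0(z)=2z$, and construct $f_n=f_{n-1}+g_n$ and
half-strips $T_n$, which leave every compact set, such that
\begin{equation}\label{eq:small}
 |g_n(z)|+(1+|z|)\,|g_n'(z)|\leq\varepsilon_n(1+|z|)^{-2}\qquad(z\notin T_n).
\end{equation}
Here $\varepsilon:=\sum\varepsilon_n$ is very small. The function will be
$f:=\lim f_n$. At the same time we construct points $e_n$, with $\re e_n=4^n$ and
$\im e_n$ within one percent of $2^{-n}$. We also construct closed disks $N_n$
around $e_n$ such that
\begin{equation}\label{eq:arg}
 |\arg(f_n^n)'|<1-2^{-n-1}\ \text{ on }N_n,\qquad
 \operatorname{diam}f_n^k(N_n)<2^{-n-5}\quad(0\leq k\leq n).
\end{equation}

Start with $e_0:=1+i$. Given $f_{n-1}$, let $z^*$ be the preimage of $e_{n-1}$
close to $e_{n-1}/2$. By \eqref{eq:small}, $|\arg f_{n-1}'|<2^{-n-2}$ near $z^*$.
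Let $w_n:=z^*+\delta$, where $\delta>0$ is so small that $f_{n-1}([z^*,w_n])$ lies
in the interior of $N_{n-1}$. Set
\[ e_n:=4^n+i\im w_n,\qquad
   T_n:=\{z:\ \re z>\re w_n,\ |\im(z-w_n)|<2^{-n-3}\}. \]
Choose a positive continuous function $\rho$ on $[w_n,e_n]$, with $\rho(w_n)=1$ and
with very small integral. Apply Proposition~\ref{prop:arakelyan} to the function
that equals $0$ outside $T_n$ and equals $\rho\cdot f_{n-1}'(w_n)-f_{n-1}'$ on
$[w_n,e_n]$. Let $g_n$ be the primitive of $u$ that tends to zero along the
negative real axis.

If the approximation is close enough, then integrating along that axis and along
circular arcs gives \eqref{eq:small}. On $[w_n,e_n]$, the derivative $f_n'$ is
close to $\rho\cdot f_{n-1}'(w_n)$. So $f_n$ maps all of $[z^*,e_n]$ into the
interior of $N_{n-1}$, and the first inequality of \eqref{eq:arg} holds on this
segment. A sufficiently small disk $N_n$ completes the step. These conditions are
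open, and we choose all later $\varepsilon_k$ so small that they hold for $f$.

Let $L$ be the inverse branch of $f$ close to $z\mapsto z/2$. Let
$\tau_0:=[i,e_0]$. For $n\geq1$, let $\tau_n$ be the polygonal arc from
$L(e_{n-1})$ via $w_n$ to $e_n$. Since the later perturbations are much smaller
than $\delta$, the arc $\tau_n$ is almost horizontal, and $L$ is defined near
$\tau_{n-1}$.

By \eqref{eq:small}, a point $z\in L^j(\tau_n)$ lies within
$O(\varepsilon(1+|z|)^{-2})$ of $2^{-j}\tau_n$. For $j\geq1$, this arc therefore
passes below $T_1,\dots,T_n$ and stays to the left of the other half-strips. So all
iterates of $L$ are defined on a common neighborhood of $\tau_n$, where they
converge to the repelling fixed point $p$ of $f$ near $0$. The same is true near
the positive imaginary axis.

\emph{The teeth.} The arcs $\tau_0,f(\tau_1),f^2(\tau_2),\dots$ fit together to a
curve $\sigma$. Since $|\arg(f^n)'|<1$ on $\tau_n$, the real part increases
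strictly along $\sigma$. By \eqref{eq:arg}, $\sigma$ converges to a point $y$, and
stays within $1/16$ of $\tau_0$. It is the image under $f^m$ of the curve
$\sigma_m$ made up of
\[ L^m(\tau_0),\ \dots,\ L(\tau_{m-1}),\ \tau_m,\ f(\tau_{m+1}),\
   f^2(\tau_{m+2}),\ \dots . \]
The curve $\sigma_m$ converges to a point $y_m$ close to $e_m$, so $y_m\to\infty$.
Each point of $\sigma$ has a neighborhood on which all the branches
$L_m:\sigma\to\sigma_m$ of $f^{-m}$ are defined and converge to $p$.

\emph{The ray.} Let $\gamma:[0,1]\to\C$ be the following arc from $3i/4$ to
$f(3i/4)$. It goes up the imaginary axis almost to $i$, follows $\sigma$ on the
lower side to $y$, returns on the upper side, and continues upwards. Let
$\gamma(t_0)=y$. We keep so close to $\sigma$ that all $L_m$ are defined and
converge to $p$ at the points other than $y$. We also require that, alongside
$f^n(\tau_n)$, the first $n$ lifts stay within $2^{-n}$ of the corresponding lifts
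of $f^n(\tau_n)$. Then $L_m\circ\gamma$ extends continuously to $t_0$, with value
$y_m$.

For $t\in[0,1]$ and $m\geq1$, set $\gamma(t-m):=L_m(\gamma(t))$ and
$\gamma(t+m):=f^m(\gamma(t))$. On the half-plane $\{\im z\geq3/4\}$, the map $f$ is
$C^1$-close to $z\mapsto2z$. So $\gamma$ is injective on $[0,\infty)$ and tends to
$\infty$. By the functional equation, it is injective on $\R$. Thus $\gamma$ is a
fixed ray with $\gamma(t_0-m)=y_m\to\infty$, and $\gamma(t-m)\to p$ for all
$t\notin t_0+\Z$.
\end{proof}

The theorem of Douady and Hubbard has a converse \cite[Theorem 18.11]{M}, which our
arguments do not address. In the generality of Theorem~\ref{thm:main}, it would
read as follows.

\begin{question}
Let $f\in\B$ have finite order and a possibly infinite singular set, no point of
which escapes. Is every repelling periodic point of $f$ the landing point of a
periodic ray?
\end{question}

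\end{document}
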